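# Trace-class perturbations of free operators and the exact range of the Halmos density theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Shi proved that irreducible operators are dense in a properly infinite semifinite factor for every ideal norm satisfying Kuroda's condition, and asked whether the condition can be removed. We show that it is necessary in every such factor, and that when it holds even single generators are generic. In particular, irreducible operators are not trace-norm dense in $B(H)$: no trace-class perturbation of Voiculescu's circular operator is irreducible. This disproves a conjecture of Fang, Jiang, Ma, Shen, Shi and Wang. The main tool is a theorem of Kato–Rosenblum type for freely independent operators.

## 1. Introduction

Let $M$ be a properly infinite semifinite factor with separable predual and faithful normal semifinite trace $\operatorname{Tr}$. An element $x\in M$ is *irreducible* if $W^*(x)'\cap M=\mathbb C1$.

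Let $\mathcal F$ be the ideal of elements whose range projection has finite trace. As in [LSS, Shi], a *normed ideal* is a two-sided ideal $\mathcal K_\Phi$ between $\mathcal F$ and its norm closure, with a complete unitarily invariant norm $\Phi$ that dominates a positive multiple of the operator norm. It satisfies $\Phi(axb)\le\|a\|\Phi(x)\|b\|$ [LSS, Lemma 2.1.5]. The $\Phi$-closure of $\mathcal F$ is denoted $\mathcal K_\Phi^0$. *Kuroda's condition* is

$$
\Phi(e)/\operatorname{Tr}(e)\to0\quad\text{as }\operatorname{Tr}(e)\to\infty,\quad e\text{ a finite projection}.\tag{K}
$$

### Previous results

Halmos [Hal] proved that irreducible operators are norm dense in $B(H)$. Herrero [Her, Lemma 4.33] proved density in the Schatten $p$-norms for $p>1$. Norm density was extended to factors with separable predual in [FSW], and to algebras with centre in [AMSSY].

The main theorem of Shi [Shi] says that (K) implies $\Phi$-density of the irreducible operators in $M$. Problem 1.2 of that paper asks whether density holds for every $\Phi$, and the paper shows that normal operators can always be approximated.

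For $B(H)$ the remaining case is the trace norm, which is Problem A of Fang, Jiang, Ma, Shen, Shi and Wang [FJMSSW]. They obtain trace-norm approximation for large classes of operators $T$, including those for which $W^*(T)$ is of finite type I, or of type $\mathrm{II}_1$ with nontrivial centre. They also show that density is equivalent to their Conjecture 1.1: if $W^*(T)$ is a $\mathrm{II}_1$ factor, then $T$ has arbitrarily small trace-class perturbations that are direct sums of irreducible operators.

### New results

**Theorem A.** *For every $M$ and $\Phi$ as above, the following are equivalent.*

1. *Condition* (K) *holds.*
2. *For every $x\in M$, the set $\{k\in\mathcal K^0_\Phi: W^*(x+k)=M\}$ is a dense $G_\delta$ in $\mathcal K^0_\Phi$.*
3. *For every $x\in M$ and $\varepsilon>0$, there is $k\in\mathcal K_\Phi$ with $\Phi(k)<\varepsilon$ and $x+k$ irreducible.*
4. *Every coset $x+\mathcal K_\Phi$ contains an irreducible operator.*

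Shi's theorem is (1)⇒(3), with $k\in\mathcal K_\Phi^0$. The implication (1)⇒(2) strengthens its conclusion. The main new implication is (4)⇒(1). Applied to $\Phi=\max(\|\cdot\|,\|\cdot\|_1)$, it answers Shi's problem negatively in every such factor.

To state the underlying result, let $\mu_1,\dots,\mu_n$ be compactly supported probability measures on $\mathbb R$. Let $A_1,\dots,A_n$ be freely independent self-adjoint operators with these distributions. They generate a tracial von Neumann algebra $N$, and we let them act on $H=L^2(N)$.

**Theorem B.** *Suppose every $\mu_j$ has a bounded density. Let $Q$ be a von Neumann algebra with a faithful normal tracial state, and give $M=B(H)\bar\otimes Q$ the product trace. For all self-adjoint $K_1,\dots,K_n\in M\cap L^1(M)$ there is an isometry $W\in M$ such that*

$$
(A_j\otimes1+K_j)\,W=W\,(A_j\otimes 1),\qquad j=1,\dots,n.
$$

No smallness of the $K_j$ is assumed. For $n=1$ and $Q=\mathbb C$ this follows from the classical Kato–Rosenblum theorem; see [LSSW] for a semifinite version of that theorem. For two free operators, absolute continuity is not enough, and boundedness of the densities is the exact threshold.

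**Theorem C.** *Let $\mu_1,\mu_2$ be atomless and put $T=A_1+iA_2\in B(H)$.*

1. *If both measures have bounded densities, then for every trace-class $K$ the operator $T+K$ has a direct summand unitarily equivalent to $T$. It is neither irreducible nor a direct sum of irreducible operators.*
2. *Otherwise, $T+K$ is irreducible for a dense $G_\delta$ set of $K$ in the trace class.*

In both cases $W^*(T)\cong L(\mathbb F_2)$ is a $\mathrm{II}_1$ factor. So part 1 disproves Conjecture 1.1 of [FJMSSW] and answers their Problem A negatively.

**Example.** Let $\ell(h)$ denote the left creation operators on the full Fock space over $\mathbb C^2$, and let

$$T=\ell(e_1)+\ell(e_2)^*.$$

Its real and imaginary parts are $\ell(h)+\ell(h)^*$ for the orthogonal vectors $h=(e_1+e_2)/2$ and $h=(e_1-e_2)/2i$. They are free semicircular operators with the vacuum as a cyclic trace vector [VDN]. Hence every trace-class perturbation of $T$ is reducible.

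### Method and credits

For a dense set of perturbations we construct $W$ by solving $d$ linear equations in $d+1$ unknowns over a finite von Neumann algebra. A trace formula then prevents these isometries from escaping to infinity when we pass to a limit.

The operators $R_j$ below form a dual system in the sense of Voiculescu [Voi]. The form of the intertwiner is suggested by Friedrichs' method [Fri]. The dimension count and the trace formula are inspired by the finite-rank commutator arguments on trees of Julg–Valette [JV] and Linnell [Lin]. The positive results use matrix constructions in the tradition of [Hal, Wog, Shi], the Weyl–von Neumann construction, and Powers averaging [Pow].

## 2. Commutation relations

We recall the free product construction [VDN, Chapter 1]. Put $H_j=L^2(\mu_j)$ and $H_j^\circ=H_j\ominus\mathbb C1$. Let $a_j$ be multiplication by the variable and $p_j$ the projection onto $\mathbb C1$. Then

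$$
H=\mathbb C\Omega\oplus\bigoplus_{m\ge1}\ \bigoplus_{j_1\ne j_2\ne\dots\ne j_m}H_{j_1}^\circ\otimes\dots\otimes H_{j_m}^\circ .
$$

Splitting off a possible first letter from $H_j^\circ$ identifies $H$ with $H_j\otimes H(j)$, where $H(j)$ is spanned by $\Omega$ and the words not beginning with $j$. This gives a representation $\lambda_j$ of $B(H_j)$ on $H$. Splitting off the last letter gives a representation $\rho_j$.

We have $A_j=\lambda_j(a_j)$. The commutant $N'$ is generated by the operators $\tilde A_j=\rho_j(a_j)$, and $\Omega$ is a cyclic trace vector for both $N$ and $N'$. Let $P$ be the projection onto $\mathbb C\Omega$.

We use the standard relation

$$
[\lambda_j(x),\rho_k(y)]=\delta_{jk}\,([x,y]\oplus0),\tag{2.1}
$$

where $[x,y]$ acts on $H_j=\mathbb C\Omega\oplus H_j^\circ\subset H$. To see it, split off both ends of each word. Apart from the summand $H_j$ when $j=k$, this decomposes $H$ into spaces $H_j\otimes E\otimes H_k$, on which the two operators act on different tensor factors.

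**Lemma 2.1.** *If the $\mu_j$ have bounded densities, there are bounded skew-adjoint operators $L_j,R_j$ on $H$ with*

$$
[R_j,A_k]=[L_j,\tilde A_k]=\delta_{jk}P,\qquad [L_j,R_k]=0,\tag{2.2}
$$

$$
\sum_{j=1}^n[L_j,A_j]=(n-1)1+P.\tag{2.3}
$$

*Proof.* Let $w_j$ be the density of $\mu_j$, and define

$$
(r_jf)(t)=\mathrm{p.v.}\!\int\frac{f(s)w_j(s)}{s-t}\,ds .
$$

The Hilbert transform is bounded and skew-adjoint on $L^2(\mathbb R)$. Hence $r_j$ is skew-adjoint on $H_j$, with $\|r_j\|\le\pi\|w_j\|_\infty$. Also $[r_j,a_j]f=\int f\,d\mu_j$, so $[r_j,a_j]=p_j$.

Put $L_j=\lambda_j(r_j)$ and $R_j=\rho_j(r_j)$. Then (2.2) follows from (2.1). Moreover $[L_j,A_j]=\lambda_j(p_j)$ is the projection onto $H(j)$. The sum of these projections is $n$ on $\Omega$ and $n-1$ on every nonempty word, which gives (2.3). ∎

## 3. Proof of Theorem B

Represent $M$ on $\mathcal H=H\otimes L^2(Q)$. In this section we write $A_j,\tilde A_j,L_j,R_j,P$ for their tensor products with $1$, and $\Omega$ for $\Omega\otimes1$. Put

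$$
\mathfrak m=M\cap L^1(M),\qquad \mathcal S=\{A_1,\dots,A_n\}'\cap M=N'\bar\otimes Q,
$$

$$
\omega(X)=\langle X\Omega,\Omega\rangle=\operatorname{Tr}(PX)\qquad(X\in M).
$$

The state $\omega$ restricts to a faithful trace on $\mathcal S$, and $\Omega$ is cyclic for $\mathcal S$. We identify $\mathcal H$ with $L^2(\mathcal S,\omega)$, on which $\mathcal S$ acts by left multiplication. Vectors are thus operators affiliated with $\mathcal S$, and can also be multiplied on the right by elements of $\mathcal S$.

We need three elementary facts.

**(F1)** *For $Z\in M$, we have $PZ=0$ if and only if $Z^*\Omega=0$. For $Z\in\mathcal S$ this forces $Z=0$.*

Indeed, $Z^*$ commutes with $1\otimes Q'$, and $(1\otimes Q')\Omega$ is dense in $P\mathcal H$.

**(F2)** *For $a,b\in\mathcal S$ we have $\|aPb\|_1\le\|a\Omega\|\,\|b^*\Omega\|$. The span of $\mathcal SP\mathcal S$ is dense in $L^1(M)$.*

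The inequality is Hölder's. If $Z\in M=L^1(M)^*$ annihilates the span, then $\langle Za\Omega,b^*\Omega\rangle=0$ for all $a,b\in\mathcal S$, so $Z=0$.

**(F3)** *If $\zeta$ is affiliated with a finite von Neumann algebra and $\zeta e=0$ for a projection $e$ in that algebra, then the algebra contains a partial isometry $v$ with $v^*v=e$ and $v^*\zeta=0$.*

The left and right supports of $\zeta$ are equivalent, and by finiteness so are their complements.

Given a self-adjoint tuple $K=(K_j)$ in $\mathfrak m$, call $X\in M$ a *$K$-intertwiner* if $(A_j+K_j)X=XA_j$ for all $j$. The $K$-intertwiners form a $\sigma$-weakly closed right $\mathcal S$-module. If $X$ and $Y$ are $K$-intertwiners, then $Y^*X\in\mathcal S$. Consequently the partial isometry in the polar decomposition of a $K$-intertwiner is again a $K$-intertwiner.

Define the $\mathcal S$-bimodule

$$
\mathcal E=\mathcal S+\operatorname{span}\{aR_jb: a,b\in\mathcal S,\ 1\le j\le n\}.
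$$

By (2.2),

$$
[aR_jb,A_k]=\delta_{jk}\,aPb\qquad(a,b\in\mathcal S).\tag{3.1}
$$

### Step 1. Intertwiners for a dense set of perturbations

**Lemma 3.1.** *If the self-adjoint operators $K_j$ lie in $\operatorname{span}\mathcal SP\mathcal S$, then $\mathcal E$ contains an injective $K$-intertwiner.*

*Proof.* Write $K_j=\sum_{i\in I_j}c_iPb_i$ with $b_i,c_i\in\mathcal S$, where $I_1,\dots,I_n$ partition $\{1,\dots,d\}$. Put $D_0=1$, and $D_i=c_iR_j$ for $i\in I_j$. We look for

$$
X=\sum_{l=0}^dD_ly_l,\qquad y_l\in\mathcal S.
$$

By (3.1), $[X,A_j]=\sum_{i\in I_j}c_iPy_i$. The intertwining equations $[X,A_j]=K_jX$ therefore hold provided that

$$
Py_i=Pb_iX,\qquad i=1,\dots,d.\tag{3.2}
$$

By (F1), this system is equivalent to

$$
\sum_{l=0}^dy_l^*\zeta_{li}=0\quad(1\le i\le d),\qquad\text{where }\ \zeta_{li}=D_l^*b_i^*\Omega-\delta_{li}\Omega\in L^2(\mathcal S).
$$

Set $\zeta_{l0}=0$. The matrix $\zeta=(\zeta_{li})_{0\le l,i\le d}$ is affiliated with $M_{d+1}(\mathcal S)$ and satisfies $\zeta e_{00}=0$. By (F3) there is $v\in M_{d+1}(\mathcal S)$ with $v^*v=e_{00}$ and $v^*\zeta=0$. The entries $y_l=v_{l0}$ solve (3.2) and satisfy $\sum_l y_l^*y_l=1$.

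The kernel projection $p$ of the resulting intertwiner $X$ lies in $\mathcal S$, since $X^*X\in\mathcal S$. For $i\ge1$, equation (3.2) gives $Py_ip=0$, so $y_ip=0$ by (F1). Then $y_0p=Xp=0$ as well. Hence $p=\sum_l y_l^*y_lp=0$. ∎

### Step 2. A trace formula

**Lemma 3.2.** *Let $X\in\mathcal E$, and let $Y\in M$ satisfy $[A_j,Y]\in\mathfrak m$ for all $j$. Then*

$$
\omega(XY-YX)=\sum_j\Big(\operatorname{Tr}\big([L_j,X][A_j,Y]\big)-\operatorname{Tr}\big([A_j,X][L_j,Y]\big)\Big).\tag{3.3}
$$

*Proof.* All terms are defined, because $[A_j,X]\in\mathfrak m$ by (3.1). By linearity we may take $X=a$ or $X=aR_kb$, with $a,b\in\mathcal S$.

First let $a,b$ belong to the $*$-algebra $\mathcal S_0$ generated by the $\tilde A_j$ and $1\otimes Q$. By (2.2) and the Leibniz rule, $[L_j,X]\in\mathfrak m$. By (2.3) and the Jacobi identity,

$$
[P,X]=\sum_j\Big([L_j,[A_j,X]]-[A_j,[L_j,X]]\Big).
$$

Now $\omega(XY-YX)=\operatorname{Tr}([P,X]Y)$. Also $\operatorname{Tr}([G,Z]Y)=-\operatorname{Tr}(Z[G,Y])$ for $Z\in\mathfrak m$ and $G\in M$. Together these give (3.3).

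For general $a,b\in\mathcal S$, Kaplansky's theorem gives bounded sequences in $\mathcal S_0$ converging $*$-strongly to $a$ and $b$. The corresponding operators $X_m$ are uniformly bounded and converge strongly to $X$. By (3.1) and (F2), $[A_j,X_m]\to[A_j,X]$ in $L^1(M)$. Furthermore $[L_j,X_m]\to[L_j,X]$ $\sigma$-weakly, and these operators are paired with the fixed element $[A_j,Y]\in L^1(M)$. So every term of (3.3) passes to the limit. ∎

Define the self-adjoint operator

$$
C_K=P+\sum_j[L_j,K_j]\in\mathfrak m .
$$

The map $K\mapsto C_K$ is continuous for the $L^1$-norm.

**Proposition 3.3.** *For $K$ as in Lemma 3.1, there is an isometric $K$-intertwiner $W$ with*

$$
\omega(y)=\operatorname{Tr}(C_K\,WyW^*)\qquad\text{for all }y\in\mathcal S.\tag{3.4}
$$

*Proof.* Let $X_0=W|X_0|$ be the polar decomposition of the intertwiner from Lemma 3.1. Then $W$ is an isometric $K$-intertwiner. For $s\in\mathcal S$, put $X=X_0s\in\mathcal E$. We have $[A_j,X]=-K_jX$ and $[A_j,W^*]=W^*K_j$. Lemma 3.2 with $Y=W^*$ gives

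$$
\begin{aligned}
\omega(XW^*)-\omega(W^*X)&=\sum_j\operatorname{Tr}\big(K_j[L_j,X]W^*+K_jX[L_j,W^*]\big)\\
&=\sum_j\operatorname{Tr}\big(K_j[L_j,XW^*]\big)=-\sum_j\operatorname{Tr}\big([L_j,K_j]XW^*\big).
\end{aligned}
$$

Thus $\omega(W^*X)=\operatorname{Tr}(C_KXW^*)$, which is (3.4) for $y=|X_0|s$. Since $|X_0|\in\mathcal S$ is injective, $|X_0|\mathcal S$ is $\sigma$-weakly dense in $\mathcal S$. Both sides of (3.4) are normal in $y$, so (3.4) holds on all of $\mathcal S$. ∎

### Step 3. Passing to the limit

Let $K$ be an arbitrary self-adjoint tuple in $\mathfrak m$. By (F2), choose self-adjoint tuples $K^{(m)}$ in $\operatorname{span}\mathcal SP\mathcal S$ converging to $K$ in $L^1$. Let $W_m$ be the corresponding isometries from Proposition 3.3.

For any contractions $u_m\in\mathcal S$,

$$
(A_j+K_j)W_mu_m-W_mu_mA_j=(K_j-K_j^{(m)})W_mu_m\longrightarrow0\quad\text{in }L^1(M).
$$

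Pairing with elements of $\mathfrak m$ shows that every $\sigma$-weak cluster point of $(W_mu_m)$ is a $K$-intertwiner.

By Zorn's lemma, choose a $K$-intertwining partial isometry $V$ that is maximal under extension; a priori it may be zero. Put $q=V^*V\in\mathcal S$. We must prove that $q=1$.

Let $z$ be the central support of $1-q$ in $\mathcal S$. Maximality implies

$$
X\text{ a $K$-intertwiner and }X^*V=0\quad\Longrightarrow\quad Xz=0.\tag{3.5}
$$

Indeed, if $Xz\neq0$, then $Xy(1-q)\ne0$ for some $y\in\mathcal S$. The polar part of this operator could be added to $V$, contradicting maximality.

Apply (F3) to $\zeta_m=(W_m^*V\Omega)\,q\in L^2(\mathcal S)$. This gives $v_m\in\mathcal S$ with

$$
v_m^*v_m=1-q,\qquad v_m^*\zeta_m=0.
$$

Put $X_m=W_mv_m$.

**Claim.** *For every $\xi\in\mathcal H$, we have $\|X_m^*\xi\|_{L^1(\mathcal S)}\to0$.*

Let $u_m\in\mathcal S$ be contractions, and let $X$ be a $\sigma$-weak cluster point of $(X_mu_m)$. Then $X$ is a $K$-intertwiner, and $X=Xz$ because $v_m=v_mz$. For every $m$,

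$$
\big((X_mu_m)^*V\Omega\big)q=u_m^*v_m^*\zeta_m=0,
$$

so $(X^*V\Omega)q=0$. Since $X^*V\in\mathcal S$, this says that $X^*V=X^*Vq=0$. By (3.5), $X=Xz=0$.

Hence $X_mu_m\to0$ $\sigma$-weakly for every choice of contractions $u_m\in\mathcal S$. The claim follows because

$$
\|X_m^*\xi\|_{L^1(\mathcal S)}=\sup_{u\in\mathcal S,\ \|u\|\le1}|\langle\xi,X_mu\Omega\rangle|.
$$

To finish, write the positive normal functional $\operatorname{Tr}(|C_K|\,\cdot\,)$ on $M$ as $\sum_{i\ge1}\langle\,\cdot\,\xi_i,\xi_i\rangle$, with $\sum_i\|\xi_i\|^2<\infty$. Fix $r\in\mathbb N$ and $\delta>0$. Let $e_{m,i}\in\mathcal S$ be the spectral projection of the affiliated operator $|(X_m^*\xi_i)^*|$ for $(\delta,\infty)$, and put

$$f_m=1-\bigvee_{i\le r}e_{m,i}.$$

Then $\|f_mX_m^*\xi_i\|\le\delta$ for $i\le r$. By the claim and Chebyshev's inequality, $\omega(f_m)\to1$.

Apply (3.4) for $K^{(m)}$ to $y=v_mf_mv_m^*$. Since $C_K\le|C_K|$, we obtain

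$$
\begin{aligned}
\omega((1-q)f_m)&=\operatorname{Tr}\big(C_{K^{(m)}}X_mf_mX_m^*\big)\\
&\le\|C_{K^{(m)}}-C_K\|_1+\sum_i\|f_mX_m^*\xi_i\|^2\\
&\le\|C_{K^{(m)}}-C_K\|_1+r\delta^2+\sum_{i>r}\|\xi_i\|^2 .
\end{aligned}
$$

Let $m\to\infty$, then $\delta\to0$, then $r\to\infty$. This gives $\omega(1-q)=0$. So $V$ is an isometry, and Theorem B is proved. ∎

**Corollary 3.4.** *In Theorem B take $n=2$ and $T=(A_1+iA_2)\otimes1$. For every $K\in M\cap L^1(M)$, the algebra $W^*(T+K)'\cap M$ has a corner isomorphic to $N'\bar\otimes Q$.*

*Proof.* Apply Theorem B to the real and imaginary parts of $K$. The projection $WW^*\in M$ reduces $T+K$. The map $y\mapsto WyW^*$ is an isomorphism of $\mathcal S$ onto the corresponding corner of $W^*(T+K)'\cap M$, with inverse $Z\mapsto W^*ZW$. ∎

## 4. Proof of Theorem A

The implications (2)⇒(3)⇒(4) are immediate.

### (4)⇒(1)

Suppose (K) fails. Then there is $c>0$ such that $\Phi(f)\ge c\operatorname{Tr}(f)$ for finite projections $f$ of arbitrarily large trace. By comparison and unitary invariance, every finite projection $e$ lies under such an $f$.

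Let $0\le x\in\mathcal K_\Phi$. By Dixmier's averaging theorem in the finite factor $fMf$, the element $\frac{\operatorname{Tr}(fxf)}{\operatorname{Tr}(f)}f$ is a norm limit of convex combinations of unitary conjugates of $fxf$. On $fMf$ we have $\Phi\le\Phi(f)\|\cdot\|$, so the convergence also holds in $\Phi$. Therefore

$$
c\operatorname{Tr}(exe)\le c\operatorname{Tr}(fxf)\le\frac{\operatorname{Tr}(fxf)}{\operatorname{Tr}(f)}\Phi(f)\le\Phi(x).
$$

Taking the supremum over $e$ gives $\operatorname{Tr}(x)<\infty$. By polar decomposition, $\mathcal K_\Phi\subset M\cap L^1(M)$.

Write $M\cong B(H)\bar\otimes Q$ with $Q$ a finite factor. The trace of $M$ is a multiple of the product trace. Take $\mu_1,\mu_2$ semicircular. By Corollary 3.4, the coset $(A_1+iA_2)\otimes1+\mathcal K_\Phi$ contains no irreducible operator, so (4) fails.

### (1)⇒(2)

*The set is a $G_\delta$.* Represent $M$ on a separable Hilbert space. Let $\varrho$ metrize the strong topology on the ball of radius 2, and let $(z_l)$ be strongly dense in the unit ball. By Kaplansky's theorem, $W^*(y)=M$ if and only if for all $l,m$ there is a $*$-polynomial $p$ with $\|p(y)\|<2$ and $\varrho(p(y),z_l)<1/m$. For fixed $l,m$ this condition on $y$ is norm open, hence $\Phi$-open.

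*The set is dense.* We use the following result [LSS, Theorem 3.2.2]. Under (K), every self-adjoint element of a countably decomposable, properly infinite, semifinite algebra can be changed, by an element of $\mathcal K_\Phi^0$ of arbitrarily small $\Phi$-norm, into a diagonal operator $\sum_i t_ie_i$. Here the $e_i$ are orthogonal projections with sum 1. Taking real parts, we may assume $t_i\in\mathbb R$.

If $M$ is of type I, normalize minimal projections to have trace 1. Let $\kappa$ be the value of $\Phi$ on projections of trace 1. If $y=ye$ or $y=ey$ for a projection $e$ of trace at most 1, then $\Phi(y)\le\kappa\|y\|$. A series of such elements with small total operator norm therefore converges to a $\Phi$-small element of $\mathcal K_\Phi^0$.

Write $x=a+ib$ with $a,b$ self-adjoint. We make finitely many arbitrarily small self-adjoint changes to $a$ and $b$ within $\mathcal K_\Phi^0$, keeping their names.

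*Step 1.* By compactness of the spectrum, there is $\alpha\in\mathbb R$ all of whose neighbourhoods have infinite spectral projection for $a$. Choose $\delta_k>0$ with small sum. There are orthogonal projections $f_k$ of trace 1 and real numbers $\beta_k$ with

$$
\|(a-\alpha)f_k\|\le\delta_k,\qquad\|f_kbf_k-\beta_kf_k\|\le\delta_k .
$$

To construct $f_k$, note that $e=1_{[\alpha-\delta_k,\alpha+\delta_k]}(a)\wedge(1-\sum_{l<k}f_l)$ is infinite. So $ebe\in eMe$ has an infinite spectral projection for some interval of length $\delta_k$. Take $f_k$ under that projection.

After discarding alternate terms and relabelling, we may assume that $f=\sum_kf_k$ has infinite complement. Subtract $(a-\alpha)f+f(a-\alpha)(1-f)$ from $a$, and subtract $\sum_k(f_kbf_k-\beta_kf_k)$ from $b$. Both changes are series of the kind described above. Now

$$
a=\alpha f+(1-f)a(1-f),\qquad f_kbf_k=\beta_kf_k .
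$$

Apply the quoted theorem to $(1-f)a(1-f)$ in $(1-f)M(1-f)$, and subdivide the resulting projections. We get $a=\sum_{g\in\mathcal G}\alpha_gg$, where $\mathcal G$ is a countable partition of unity into nonzero projections of trace at most 1 that includes all the $f_k$. A summable change of the $\alpha_g$ makes them distinct. Then $\mathcal G\subset W^*(a)$.

*Step 2.* For each $g\in\mathcal G\setminus\{f_1\}$, choose $u_g$ with $u_g^*u_g=g$ and $u_gu_g^*\le f_1$. Invertible elements are norm dense in the finite algebra $gMg$. So there are $d_g\in gMg$, with $\sum_g\|d_g\|$ small, such that each $u_g^*bg+d_g$ is invertible in $gMg$. Add $\sum_g(u_gd_g+d_g^*u_g^*)$ to $b$.

Now $f_1bg$ has right support $g$. Its polar part $v_g$ satisfies $v_g^*v_g=g$ and $v_gv_g^*\le f_1$, with equality when $g$ is one of the $f_k$. Put $v_{f_1}=f_1$.

*Step 3.* Choose self-adjoint contractions $h_k$ that generate $f_1Mf_1$, and add $\sum_k\delta_kv_{f_k}^*h_kv_{f_k}$ to $b$. This does not change the blocks $f_1bg$ for $g\ne f_1$. Hence $W^*(a,b)$ contains every $v_g$. It also contains

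$$
v_{f_k}bv_{f_k}^*=\beta_kf_1+\delta_kh_k\qquad(k\ge1),
$$

and therefore contains $f_1Mf_1$. Finally $gMg'=v_g^*(f_1Mf_1)v_{g'}$ for all $g,g'\in\mathcal G$. So $W^*(a+ib)=M$. ∎

## 5. Proof of Theorem C

For part 1, Theorem B with $Q=\mathbb C$ gives the direct summand. By Corollary 3.4, $W^*(T+K)'$ has a corner of type $\mathrm{II}_1$. If $T+K$ were a direct sum of irreducible operators, the identity of this commutant would be a sum of minimal projections, and the commutant would be of type I.

For part 2, call a pair $(A,B)$ of bounded self-adjoint operators on $H$ *thin* if it has the following property. For every $\eta\in H$ and $\varepsilon>0$, there are finitely many intervals $I_i$ and vectors $\xi_i\in1_{I_i}(A)H$ such that

$$
\sum_i|I_i|<\varepsilon,\qquad\eta\in\overline{\textstyle\sum_iW^*(A,B)\xi_i}.
$$

The intervals may repeat, and are counted with multiplicity.

For orthonormal vectors $\eta,\eta'$ and $\gamma>0$, let $U(\eta,\eta',\gamma)$ be the set of $S\in B(H)$ such that $|\langle Z\eta,\eta'\rangle|<\gamma$ for every contraction $Z\in W^*(S)'$. This set is norm open, since its complement is closed by weak compactness of the unit ball.

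**Lemma 5.1.** *If $(A,B)$ is thin, then $A+iB$ lies in the trace-norm closure of every $U(\eta,\eta',\gamma)$.*

*Proof.* Fix $\varepsilon>0$ and take $I_i,\xi_i$ for $1\le i\le r$ as in the definition. Choose noncommutative polynomials $q_i$ with $\|\eta-\sum_iq_i(A,B)\xi_i\|<\gamma/2$.

Partition $\mathbb R$ into intervals $J$ of length $\delta$, and pick points $t_J\in J$. Let $F$ be the projection onto the span of the vectors $1_J(A)\xi_i$. Its range contains every $\xi_i$, and its rank is at most $\varepsilon/\delta+2r$. It commutes with $A_\delta=\sum_Jt_J1_J(A)$, and $\|A-A_\delta\|\le\delta$.

Choose a self-adjoint $D=FDF$ with $\|D-A_\delta F\|\le\delta$, whose eigenvalues on $FH$ are simple and avoid the countably many eigenvalues of $F^\perp AF^\perp$. Put $A'=D+F^\perp AF^\perp$. With $G=AF-D$ we have $A-A'=G+G^*F^\perp$, $G=GF$ and $\|G\|\le2\delta$. Thus

$$
\|A-A'\|\le4\delta,\qquad\|A-A'\|_1\le4(\varepsilon+2r\delta).
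$$

Choose a self-adjoint $B'$ with $\|B-B'\|_1<\delta$ such that all matrix entries of $FB'F$, in an eigenbasis of $D$ on $FH$, are nonzero.

Let $Z\in W^*(A',B')'$ be a contraction. It commutes with the rank-one projections onto these basis vectors, since they are spectral projections of $A'$. Commutation with $B'$ then forces $Z$ to act as a single scalar $c$ on $FH$. So $Z\tilde\eta=c\tilde\eta$ for $\tilde\eta=\sum_iq_i(A',B')\xi_i$. For small $\delta$ we have $\|\eta-\tilde\eta\|<\gamma/2$, and hence

$$
|\langle Z\eta,\eta'\rangle|=|\langle(Z-c)(\eta-\tilde\eta),\eta'\rangle|<\gamma .
$$

Thus $A'+iB'\in U(\eta,\eta',\gamma)$. For small $\delta$, its trace-norm distance from $A+iB$ is less than $5\varepsilon$. ∎

**Lemma 5.2.** *Suppose $\mu_1$ has no bounded density and $\mu_2$ is atomless. If $A,B$ are self-adjoint and $A-A_1$, $B-A_2$ are compact, then $(A,B)$ is thin.*

*Proof.* Fix $\eta$ and $\varepsilon$. The ratios $\mu_1(I)/|I|$ are unbounded over bounded open intervals $I$. So there are such an interval $I$ and a continuous $h:\mathbb R\to[0,1]$ supported in $I$ with

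$$\theta:=\int h^2\,d\mu_1>20|I|/\varepsilon.$$

Put $m=\lceil9/\theta\rceil\le10/\theta$. Then $m|I|<\varepsilon/2$.

The function $\varphi(t)=\exp\big(2\pi i\,\mu_2((-\infty,t])\big)$ is continuous, and $\int\varphi^kd\mu_2=0$ for $k\ne0$. Put $v=\varphi(A_2)$, and let $\Pi$ be the projection onto the words beginning with 1. For $k\ne0$, the unitary $v^k$ maps $\Pi H$ into the words beginning with 2. Hence the projections $v^k\Pi v^{-k}$ are mutually orthogonal.

For $\xi\in\ker\Pi=H(1)$ we have $\|h(A_1)\xi\|=\sqrt\theta\,\|\xi\|$. It follows that for all $\xi\in H$,

$$
\sqrt\theta\,\|\xi\|\le\|h(A_1)\xi\|+2\|\Pi\xi\|.
$$

Apply this to $v^{-k}\xi$ for $k=1,\dots,m$. Minkowski's inequality gives

$$
3\|\xi\|\le\sqrt{m\theta}\,\|\xi\|\le\Big(\sum_{k=1}^m\|h(A_1)v^{-k}\xi\|^2\Big)^{1/2}+2\|\xi\|.
$$

Thus $\sum_{k=1}^mv^kh(A_1)^2v^{-k}\ge1$. Since $h$ and $\varphi$ are continuous,

$$
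G=\sum_{k=1}^m\varphi(B)^kh(A)^2\varphi(B)^{-k}\in W^*(A,B)
$$

is a compact perturbation of this invertible operator. So $G$ is self-adjoint and Fredholm. Let $e$ be its kernel projection, and write $\eta=e\eta+G\zeta$.

The vector $G\zeta$ lies in $\sum_kW^*(A,B)\xi_k$, where $\xi_k=h(A)^2\varphi(B)^{-k}\zeta\in1_I(A)H$. This uses $m$ intervals of total length less than $\varepsilon/2$.

The finite-rank projection $e$ is a finite sum of minimal projections $e_l$ of $W^*(A,B)$. If $e_l\eta\ne0$, then $W^*(A,B)$ acts irreducibly on $\overline{W^*(A,B)e_l\eta}$, so every nonzero vector of that subspace is cyclic for it. The subspace reduces $A$, so such a vector can be chosen in $1_J(A)H$ for an arbitrarily short interval $J$. This accounts for $e\eta$ using finitely many further intervals of total length less than $\varepsilon/2$. ∎

We can now prove part 2. Interchanging real and imaginary parts if necessary, assume that $\mu_1$ has no bounded density. By Lemmas 5.1 and 5.2, each set $\{K:T+K\in U(\eta,\eta',\gamma)\}$ is open and dense in the trace class.

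Intersect these sets over a countable dense family of orthonormal pairs and over $\gamma=1,\frac12,\frac13,\dots$. By Baire's theorem the intersection is a dense $G_\delta$. An operator $K$ belongs to it exactly when $\langle Z\eta,\eta'\rangle=0$ for all $Z\in W^*(T+K)'$ and all $\eta\perp\eta'$. This says precisely that $T+K$ is irreducible. ∎
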